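\documentclass{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\aA}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\w}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\inte}{\mathrm{int}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
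\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[$(-2)$-spheres, $(-1)$-tori and symplectic mapping class groups]{Symplectic $(-2)$-spheres, $(-1)$-tori and the symplectic mapping class groups of rational 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\w$ be a symplectic form on $\CP^2\# n\overline{\CP^2}$ with reduced class $(1|c_1,\dots,c_n)$. We compute its symplectic Torelli group whenever $c_1+\dots+c_{10}<3$, which includes all forms with $n\le 9$. In particular, the symplectic mapping class group of a monotone del Pezzo surface of degree $1$, $2$ or $3$ is the orbifold fundamental group of its moduli space. The bound is sharp. For an arbitrary form, we show that the abelianized Torelli group is finitely generated if and only if $3(c_1+\dots+c_9)+c_{10}<9$. Hence, for every $n\ge10$, there are forms without Lagrangian spheres whose symplectic mapping class group is not finitely generated.
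\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper studies the symplectic mapping class group of $X_n=\CP^2\# n\overline{\CP^2}$, and how far algebraic geometry controls it. For $n\ge3$, a diffeomorphism and a rescaling make any symplectic form $\w$ \textbf{reduced}. This means that its class $H-\sum c_iE_i$, written $(1|c_1,\dots,c_n)$, satisfies $c_1\ge\dots\ge c_n>0$ and $c_1+c_2+c_3\le1$. The classes of Lagrangian spheres form a finite root system $\Gamma_L(\w)$, and by \cite{LW} there is an exact sequence
\begin{equation}\label{e:smc}
1\to G(\w)\to\pi_0\Symp(X_n,\w)\to W(\Gamma_L(\w))\to1 .
\end{equation}
Here $G(\w)=\pi_0\Symp_h(X_n,\w)$ is the \textbf{Torelli group}, formed by the mapping classes acting trivially on homology. At most one component of $\Gamma_L(\w)$ is not of type $\aA$. The \textbf{type} of $\w$ is the type of that component, or $\aA$ if there is none.

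The Torelli group is trivial for $n\le4$ \cite{LLW15}. Seidel \cite{Sei} and Evans \cite{Ev} computed it for the monotone $X_5$, and J.~Li, T.-J.~Li and W.~Wu \cite{LLW22} did so for every form on $X_5$. The strongest result we know is their sequel \cite{LLWT}. It assumes that $\w$ is \emph{positive}, that is, $\sum c_i<3$. Under this assumption it computes $G(\w)$ in types $\aA$ and $\DD$, and shows that Lagrangian Dehn twists generate in every type. This answers a question of Donaldson for positive forms.

Two problems remain. The first is type $\EE$, which \cite{LLWT} reduces to the monotone $X_6,X_7,X_8$, and for which even finite generation is posed there as a question. The second is that of non-positive forms. There one has Donaldson's question, and its weaker version from \cite{LLW22}: is $G(\w)$ trivial for generic $\w$?

Our answers are governed by one integer. Put $c_i=0$ for $i>n$, and
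\[
h(\w)=\Big\lfloor \frac{c_{10}}{3-c_1-\dots-c_9}\Big\rfloor .
\]
The denominator is positive because $\sum c_i^2<1$. So $h(\w)=0$ exactly when $c_1+\dots+c_{10}<3$. This holds for all forms with $n\le9$ and for all positive forms. Let $M_k$ be the variety of ordered $k$-tuples of points of $\CP^2$ in general position, modulo $PGL_3(\CC)$. It is the moduli space of marked del Pezzo surfaces of degree $9-k$.

\begin{thm}[Main Theorem 1]\label{t:main1}
Let $\w$ be a reduced form on $X_n$ with $h(\w)=0$.
\begin{itemize}
\item If $\w$ is of type $\aA$, then $G(\w)$ is trivial.
\item If $\w$ is of type $\DD_k$, then $G(\w)\cong\pi_0\Diff^+(S^2,k)$, the pure sphere braid group on $k$ strands modulo its centre.
\item If $\w$ is of type $\EE_k$, $k=6,7,8$, then $G(\w)\cong\pi_1(M_k)$.
\end{itemize}
\end{thm}

\begin{cor}\label{c:dP}
If $h(\w)=0$, then $G(\w)$ and $\pi_0\Symp(X_n,\w)$ are finitely presented. For a monotone form on $X_k$, $k=6,7,8$, symplectic monodromy is an isomorphism
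\[
\pi_1^{\mathrm{orb}}\big(M_k/W(\EE_k)\big)\xrightarrow{\ \cong\ }\pi_0\Symp(X_k,\w).
\]
\end{cor}

For presentations of these orbifold groups in degrees $3$ and $2$, see \cite{Loo,ABL}. The inequality in Theorem \ref{t:main1} must be strict: the type $\aA$ class $(1|\frac3{10},\dots,\frac3{10})$ on $X_{11}$ has nontrivial Torelli group (Proposition \ref{p:sharp}). Our second theorem applies to every form.

\begin{thm}[Main Theorem 2]\label{t:main2}
Let $\w$ be a reduced form on $X_n$.
\begin{enumerate}
\item If $h(\w)\le2$, then $G(\w)$ is the normal closure of a finite set.
\item If $h(\w)\ge3$, then the abelianization of $G(\w)$ has infinite rank.
\end{enumerate}
\end{thm}

For example, $h=3$ when $c_1=\dots=c_9=0.33$ and $c_{10}=0.1$. Perturbing this class and adding small blow-ups gives a negative answer to Donaldson's question for rational surfaces, and to its weaker version.

\begin{cor}
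For every $n\ge10$ there is a nonempty open set of symplectic classes for which $X_n$ contains no Lagrangian sphere and $\pi_0\Symp(X_n,\w)$ is not finitely generated.
\end{cor}

In particular, for these classes the monodromy of a family over a quasi-projective variety is never surjective. We do not determine $G(\w)$ when $h(\w)\ge1$, and we do not know whether it is finitely generated when $h(\w)$ is $1$ or $2$.

\subsection*{The strategy}
We view $G(\w)$ as the fundamental group of a moduli space of tamed almost complex structures. A Nakai--Moishezon criterion, proved in Appendix \ref{a:NM}, shows that up to codimension $4$ this space is the complement of walls of two kinds. They carry a $(-2)$-sphere or a $(-1)$-torus of non-positive area. When $h=0$ there are no such tori. Blowing down then settles types $\aA$ and $\DD$, and reduces type $\EE$ to the monotone case.

The main case is the monotone $X_8$. We add a smooth anticanonical curve $D$ and let the eight blown-up points move on it. The $(-2)$-spheres define a Whitney stratification of the resulting families, modelled on root arrangements. Strata with at most two spheres are automatically transverse to the motion of the points. By stratified Morse theory, the deeper strata do not affect $\pi_1$ when we deform to an integrable structure.

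For Theorem \ref{t:main2} we count the components of the torus walls. These walls come from tori representing $m$ times the fibre of a rational elliptic surface. There are finitely many components for $m\le2$, and infinitely many for $m=3$.

\begin{rmk}
Several ideas are borrowed. The use of almost complex structures and linking with strata goes back to Kronheimer \cite{Kr} and McDuff \cite{McD01}; the wall-crossing viewpoint is that of \cite{LLW22,LLWT}. Comparisons with integrable structures and configurations of points appear in \cite{AGK,AKP}. Mapping classes attached to $(-1)$-tori are due to Shevchishin and Smirnov \cite{ShSm}. Our braided tori are a variant of those of Fintushel and Stern \cite{FS}, and we distinguish them by fundamental groups, as in \cite{Smith}. Infinite generation was known for $K3$ surfaces \cite{SS} and blow-ups of tori \cite{Smi}. Non-rational counterexamples to Donaldson's question are due to Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz, and were announced by Du and Li; see \cite{Kon}.
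\end{rmk}

\section{Root systems, walls, and stability of the Torelli group}

We first recall the facts we need about reduced forms and set up the moduli spaces. We then describe how the Torelli group depends on the symplectic class.

\subsection{Reduced forms and Lagrangian root systems}
We identify homology with cohomology and put $K=-3H+\sum E_i$. A \emph{symplectic class} is the class of a symplectic form with canonical class $K$. For $n\ge3$, these form the open convex cone of classes of positive square which are positive on all exceptional classes \cite{LLiu}.

The simple roots are $l_0=H-E_1-E_2-E_3$ and $l_i=E_i-E_{i+1}$. Their reflections generate a group $W$, which is realized by diffeomorphisms. A \emph{root} is a $W$-translate of a simple root, and every root is positive or negative. A class is \emph{dominant} if it pairs non-negatively with all $l_i$, so reduced symplectic classes are dominant. If $x$ is dominant and $\sigma\in W$, then $\sigma x-x$ is a non-negative combination of simple roots. Hence
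\begin{equation}\label{e:dom}
\sigma x\cdot y\ge x\cdot y\qquad\text{for dominant }x,y .
\end{equation}

We use the following known results.
\begin{itemize}
\item[(F1)] Cohomologous symplectic forms are related by a homologically trivial diffeomorphism. A reduced class of positive square is symplectic \cite{McD98,LLiu,KK}.
\item[(F2)] For a reduced form, $E_n$ has least area among exceptional classes \cite{KK}. An exceptional class of least area is represented by an embedded $J$-sphere for every tamed $J$ \cite[Lemma 1.2]{Pin}.
\item[(F3)] The class of an embedded symplectic $(-2)$-sphere is a root \cite{LL02,LW}. The group $\Symp_h$ acts transitively on such spheres in a given class \cite{BLW}.
\end{itemize}

For a reduced class $w$, the simple roots of $\Gamma_L(w)$ are the $l_i$ with $w(l_i)=0$. A component which is not of type $\aA$ is one of
\begin{align}
&\{l_0,l_2,\dots,l_k\},\ k\ge4, &&\text{where } c_1>c_2=\dots=c_{k+1}=(1-c_1)/2;\label{e:D}\\
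&\{l_0,l_1,\dots,l_{k-1}\},\ 5\le k\le8, &&\text{where } c_1=\dots=c_k=1/3.\label{e:E}
\end{align}
These have types $\DD_k$ and $\EE_k$ respectively, where $\EE_5=\DD_5$.

\subsection{Moduli spaces and blow-downs}
A \emph{surface} is $X_n$ with an almost complex structure $J$ tamed by some symplectic form of canonical class $K$. A \emph{curve} is an irreducible $J$-holomorphic curve, and a \emph{divisor} is a positive integral combination of curves. A class is \emph{effective} if a divisor represents it. By Gromov compactness this is a closed condition on $J$.

The \emph{moduli space} of a class of surfaces, possibly with extra points or curves, is its homotopy quotient by the group of homologically trivial diffeomorphisms. Up to homotopy, a map from a compact manifold to it is a smooth family of such surfaces. All our arguments concern these families.

Let $\mM_w$ be the moduli space of surfaces tamed by a form of class $w$. This condition on $J$ is $C^0$-open. The forms of class $w$ taming a given $J$ are a convex set, and the structures tamed by a given form are a contractible set. So (F1) and Moser's theorem give
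\[
\mM_w\simeq B\Symp_h(X_n,\w),\qquad G(w):=\pi_1(\mM_w)=G(\w),\qquad\text{where }[\w]=w .
\]

If $J+J'$ is invertible and $\mu=(J+J')^{-1}(J-J')$ has spectral radius less than $1$, then
\begin{equation}\label{e:cayley}
J_t=J'(1+t\mu)(1-t\mu)^{-1}
\end{equation}
is a path of almost complex structures from $J'$ to $J$. It preserves every subspace invariant under both.

\begin{lma}\label{l:straight}
Suppose each surface in a moduli space defined by a $C^0$-open condition carries a set $\Sigma$, which is finite or is a union of embedded curves with normal crossings. Requiring $J$ to be integrable near $\Sigma$ does not change the weak homotopy type. The deformations can be taken $C^0$-small and supported near $\Sigma$, with $\Sigma$ holomorphic throughout.
\end{lma}

\begin{proof}
By \eqref{e:cayley}, with $t$ a cut-off function, it suffices to deform germs in a way that keeps integrable germs integrable. At an isolated point or a node, take coordinates in which the branches are linear. Pulling back by dilations deforms $J$ to a constant structure.

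Now suppose $J$ is integrable near the nodes. For each component choose a tubular neighbourhood whose derivative is complex linear along the zero section, and which is a holomorphic product near the nodes. Fibrewise dilation deforms $J$ to the structure defined by the normal Cauchy--Riemann operator. Then scale the antilinear part of this operator to zero. Both steps fix $J$ near the nodes and on $TX|_\Sigma$, and preserve integrability. The result is integrable.
\end{proof}

We call this operation \emph{straightening}. It allows us to blow families up and down.

\begin{lma}\label{l:down}
Let $J'$ be integrable near $p$, and let $J$ be its blow-up at $p$, with exceptional class $E_n$. If $J$ is tamed in the class $w'-cE_n$, then $J'$ is tamed in the class $w'$. The converse holds for small $c$.
\end{lma}

\begin{proof}
The converse is the usual blow-up construction. For the first claim we use Sullivan's criterion, recalled in Appendix \ref{a:NM}. A nonzero closed positive current $T$ for $J'$ has a plurisubharmonic potential near $p$. So it pulls back to a nonzero closed positive current $\tilde T$ in the pulled-back class. Hence $w'\cdot T=(w'-cE_n)\cdot\tilde T>0$.
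\end{proof}

\subsection{Walls and stability}
Curves of non-negative square have positive area in every symplectic class, by the light cone lemma. The following theorem is proved in Appendix \ref{a:NM}. For $n\le9$ compare Zhang \cite{Zha}.

\begin{thm}\label{t:NM}
Let $w$ be a symplectic class. A surface lies in $\mM_w$ if and only if $w(C)>0$ for every curve $C$ of negative square.
\end{thm}

A \textbf{wall curve} is an embedded sphere of square $-2$ or an embedded torus of square $-1$. The \textbf{wall} $\mW_A$ is the moduli space of surfaces with a wall curve in the class $A$. The normal operator of a wall curve is injective of index $-2$, so $\mW_A$ is a co-oriented submanifold of codimension $2$. On $\mW_A$ the wall curve is the only divisor of class $A$, since $A^2<0$. By Gromov compactness, near $\mW_A$ the class $A$ is effective only along $\mW_A$.

Call a surface \emph{plain} if all its curves of negative square are exceptional spheres. Call it \emph{simple} if there is exactly one other, and this is a wall curve. By Theorem \ref{t:NM}, a plain surface lies in every $\mM_w$, and a simple surface in $\mW_A$ lies in $\mM_w$ exactly when $w(A)>0$.

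\begin{lma}\label{l:generic}
A generic family of dimension at most $3$ consists of plain and simple surfaces, and is transverse to the walls. A generic path consists of plain surfaces. A generic path in a wall consists of simple surfaces. If the wall curve is a torus, every exceptional class is embedded along such a path.
\end{lma}

\begin{proof}
A curve $C$ of geometric genus $g$ has index $2(g-1-K\cdot C)$. By adjunction, $C^2=-K\cdot C+2g-2+2\delta$, where $\delta\ge0$ vanishes only for embedded curves. So a curve of negative square and index at least $-2$ is an exceptional sphere or a wall curve. Standard transversality for one or two distinct curves \cite{Wen} now gives the first three claims. The perturbations can be supported away from any given curves if we only apply it to the other curves. In the last claim all rational curves have $-K\cdot C\ge1$, so an exceptional sphere cannot degenerate.
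\end{proof}

For $n\ge10$ put
\[
F=3H-E_1-\dots-E_9,\qquad T_m=mF-E_{10}\quad(m\ge1).
\]
The classes $T_m$ are dominant, and $T_m\cdot T_{m'}=-1$. For reduced $w$, we have $w(T_m)\le0$ exactly when $m\le h(w)$.

\begin{lma}\label{l:tori}
The class $T$ of a wall torus pairs non-negatively with all exceptional classes. Moreover $n\ge10$, and $T=\sigma T_m$ for some $\sigma\in W$ and $m\ge1$. If $w$ is reduced and $w(T)\le0$, then $m\le h(w)$.
\end{lma}

\begin{proof}
Exceptional classes are represented by unions of rational curves, which gives the first claim. Since $H$ is a sum of exceptional classes, every $W$-translate of $T$ has non-negative degree and multiplicities. Take a translate $dH-\sum m_iE_i$ of least degree with $m_1\ge m_2\ge\cdots$. Then $e=d-m_1-m_2-m_3\ge0$. We have $\sum m_i^2=d^2+1$ and $\sum m_i=3d+1$. With $m=m_3$, these give
\[
m-1=de+(d-m_1)(m_1-m)+(d-m_2)(m_2-m)+\sum_{i\ge3}m_i(m-m_i).
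\]
All terms are non-negative, so $m\ge1$. Since $d$, $d-m_1$ and $d-m_2$ are at least $2m$, the first three terms vanish. Thus $m_1=m_2=m$, $d=3m$ and $\sum m_i=9m+1$. If $m=1$, the class is $T_1$. If $m\ge2$, exactly one $m_i$ lies outside $\{0,m\}$. It is $1$ modulo $m$, so the class is $T_m$. The last claim follows from \eqref{e:dom}.
\end{proof}

Let $\mS(w)$ be the set of classes $A$ of wall curves with $w(A)\le0$. A \textbf{meridian} of $\mW_A$ is a loop of plain surfaces bounding a small disc transverse to $\mW_A$ at a simple surface.

\begin{prp}\label{p:stab}
Let $v,w$ be symplectic classes with $\mS(v)\subset\mS(w)$. Then $\mM_w\cap\mM_v\to\mM_w$ is $3$-connected, and the resulting map $G(w)\to G(v)$ is surjective. The set $\mS(w)\setminus\mS(v)$ is finite. The kernel is normally generated by any choice of one meridian for each component of each $\mW_A$, $A\in\mS(w)\setminus\mS(v)$.
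\end{prp}

\begin{proof}
A generic family in $\mM_w$ of dimension at most $3$ lies in $\mM_v$, and a generic path in $\mM_v$ lies in $\mM_w$. This gives the first sentence. The hyperplanes orthogonal to integral classes of square $-1$ or $-2$ are locally finite in the positive cone. So only finitely many meet the segment from $v$ to $w$.

List $\mS(w)\setminus\mS(v)$ as $A_1,\dots,A_s$, in order of non-decreasing $v$-area. Let $\mV_j\subset\mM_v$ be the open set where none of $A_1,\dots,A_j$ is effective. Then $\mV_0=\mM_v$, and $\pi_1(\mV_s)=G(w)$ by Lemma \ref{l:generic}.

Consider a divisor of class $A_j$ on a plain or simple surface in $\mM_v$. One of its components has non-positive $w$-area, so it is a wall curve of some class $A_i$. Either this curve is the whole divisor, or $v(A_i)<v(A_j)$ and so $i<j$. Hence the simple surfaces of $\mW_{A_j}$ lie in $\mV_{j-1}$, and a generic disc in $\mV_{j-1}$ leaves $\mV_j$ only at finitely many transverse crossings of $\mW_{A_j}$. So the kernel of $\pi_1(\mV_j)\to\pi_1(\mV_{j-1})$ is normally generated by meridians of $\mW_{A_j}$. Two meridians of one component are conjugate in $\pi_1(\mV_j)$ up to inversion, by a thin tube around a generic path in the wall.
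\end{proof}

By (F3), each wall of $(-2)$-spheres in this proposition is connected.

\section{Blowing down, and forms of type \texorpdfstring{$\aA$}{A} and \texorpdfstring{$\DD$}{D}}

In this section we reduce Theorem \ref{t:main1} to the monotone case. For positive forms this was done in \cite{LLWT}. Let $w$ be a reduced class on $X_n$, $n\ge5$, and let $w'=(1|c_1,\dots,c_{n-1})$. By (F2) and Lemmas \ref{l:straight} and \ref{l:down}, contracting $E_n$ defines a map $\mM_w\to\mM_{w'}$.

\begin{prp}\label{p:tower}
\leavevmode
\begin{enumerate}
\item The map $G(w)\to G(w')$ is surjective.
\item Assume $h(w)=0$. Suppose that the roots $\alpha\in\Gamma_L(w)$ with $\alpha\cdot E_n>0$ are the classes $E-E_n$, $E\in\mE$, where $\mE$ is a set of exceptional classes of $X_{n-1}$, each with total intersection number at most $1$ with the others. Let $\mY\to\mM_{w'}$ be the bundle whose fibre $U$ is the complement of the spheres in these classes. Then $\mM_w\to\mM_{w'}$ lifts to a $3$-connected map $\mM_w\to\mY$. In particular, there is an exact sequence
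\[
\pi_1(U)\to G(w)\to G(w')\to1.
\]
\end{enumerate}
\end{prp}

\begin{proof}
(1) Given a loop in $\mM_{w'}$, choose a section, straighten and blow up. After a generic perturbation away from $E_n$ the loop is plain, so it lies in $\mM_w$.

(2) The classes in $\mE$ have area $c_n$, so they are embedded for every surface in $\mM_{w'}$ by (F2). The spheres have normal crossings, so $\mY$ is a bundle. After straightening and blowing up, $\mY$ is a moduli space of structures on $X_n$. It contains $\mM_w$ as an open subset, because no class $E-E_n$ is effective on $\mM_w$.

It remains to see that a generic family in $\mY$ of dimension at most $3$ lies in $\mM_w$. Otherwise some member has a wall curve of class $A$ with $w(A)\le0$. By Lemma \ref{l:tori}, $A$ is a root. This member is tamed in the reduced class $w'-\eps E_n$. So $A$ is a positive root, $w(A)=0$ and $A\cdot E_n>0$. Then $A=E-E_n$ with $E\in\mE$, and the blown-up point lies on the sphere of class $E$. This contradicts the definition of $\mY$.
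\end{proof}

\begin{prp}\label{p:AD}
Theorem \ref{t:main1} holds in type $\aA$ and in case \eqref{e:D}. In case \eqref{e:E}, if $h(w)=0$, blowing down identifies $G(w)$ with the Torelli group of the monotone $X_k$.
\end{prp}

\begin{proof}
Let $n_0$ be $4$, $k+1$ or $k$ in the three cases, and suppose $n>n_0$. If $w(l_{n-1})>0$, then $\mE$ is empty. Otherwise $l_{n-1}$ is the end $\beta_1$ of a type $\aA$ component $\beta_1,\dots,\beta_s$. Then $\mE$ consists of the pairwise orthogonal classes $E_n+\beta_1+\dots+\beta_j$. In both situations $U$ is a simply connected $4$-manifold minus finitely many points, so $G(w)\cong G(w')$. This reduces us to $n\le n_0$. Type $\aA$ now follows from \cite{LLW15}, and only \eqref{e:D} with $n=k+1$ remains.

In that case let $f=H-E_1$. For $2\le j\le k+1$, the classes $E_j$ and $f-E_j$ have least area. They give $k$ disjoint nodal divisors of class $f$. A curve which is not a component of these has non-negative product with each of them, so any connected divisor of class $f$ equals one of them or misses them all. In the second case its components are orthogonal to all $E_j$ and $f-E_j$, so their classes are multiples of $f$, and the divisor is an embedded sphere.

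A rational divisor of class $f$ passes through every point. So, as in \cite{McD90}, the complement of the nodal divisors is an $S^2$-bundle over a surface $B$. This surface has $k$ ends and Euler characteristic $2-k$, so it is a $k$-punctured sphere. Its monodromy defines $G(w)\to\pi_0\Diff^+(S^2,k)$.

Apply Proposition \ref{p:tower} with $\mE=\{E_j,f-E_j:2\le j\le k\}$. Now $U$ is an $S^2$-bundle over the $(k-1)$-punctured sphere, and blowing up a point removes its fibre from the base. So the exact sequence maps to the Birman sequence
\[
1\to\pi_1(S^2\setminus\{k-1\text{ points}\})\to\pi_0\Diff^+(S^2,k)\to\pi_0\Diff^+(S^2,k-1)\to1,
\]
by an isomorphism on the first term. The claim follows by induction from $k=3$, where $n=4$ and both groups are trivial.
\end{proof}

\section{Monodromy of del Pezzo surfaces, and forms of type \texorpdfstring{$\EE$}{E}}

Write $\mM^k$ for the moduli space $\mM_{-K}$ of $X_k$. The universal marked del Pezzo surface defines a map $M_k\to\mM^k$. The aim of this section is the following.

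\begin{thm}\label{t:E}
For $5\le k\le8$, the map $\pi_1(M_k)\to\pi_1(\mM^k)$ is an isomorphism.
\end{thm}

A \textbf{pair} is a surface together with an embedded holomorphic torus $D$ of class $-K$. On a pair with $n\le8$ every curve has $-K\cdot C\ge0$. If equality holds, then $C$ is an embedded $(-2)$-sphere, by adjunction and the negative definiteness of $K^\perp$. By Theorem \ref{t:NM}, a pair on $X_8$ lies over $\mM^8$ exactly when it has no $(-2)$-sphere.

Let $\mP$ be the moduli space of pairs over $\mM^8$, and let $\mC$ be that of pairs on $\CP^2$. A superscript ``int'' denotes the integrable members. Thus $\mC^{\inte}$ is the homotopy quotient of the space of smooth cubics by $PGL_3(\CC)$.

\subsection{Plane cubics}

\begin{prp}\label{p:cubic}
The map $\mC^{\inte}\to\mC$ is a weak homotopy equivalence.
\end{prp}

\begin{proof}
Let $\mC_1$ be the moduli space of pairs on $X_1$. There are no roots on $X_1$, so $E_1$ is embedded on every such pair. Blowing it down identifies $\mC_1$ with the universal curve $D$ over $\mC$, and likewise for the integrable members. So it suffices to deform a family in $\mC_1$ over a ball, integrable over the boundary, to an integrable family relative to the boundary. We may assume that each $J$ is integrable near $D$.

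The spheres of class $H-E_1$ make $X_1$ a smooth $\CP^1$-bundle over an oriented sphere $S$ \cite{Gr,McD90}, and $D$ has degree two over $S$. Near a point where $D$ is tangent to a fibre, take a fibrewise holomorphic coordinate $y$. A holomorphic defining function of $D$ is holomorphic in $y$ and smooth in $s\in S$. By Weierstrass preparation,
\[
D=\{(y-a(s))^2=\delta(s)\}
\]
with $a$ and $\delta$ smooth. At the tangency, $d\delta$ is a nonzero complex multiple of the differential of the defining function. So $\delta$ is an orientation-preserving local coordinate on $S$.

Call a complex structure on $S$ \emph{adapted} if each $\delta$ is a holomorphic coordinate times a smooth nowhere vanishing function. Equivalently, $\bar\partial\delta$ is divisible by $\delta$. Adapted structures exist. Relative to any one of them, they correspond to the convex set of Beltrami differentials divisible by the functions $\delta$.

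Given an adapted structure, consider the $(0,1)$-connections on the $PGL_2(\CC)$-bundle for which $D$ is holomorphic. They exist locally, since suitable coordinates put $D$ in the form $\{y=0,\infty\}$ or $\{y^2=z\}$. The condition is affine, so they form a nonempty affine space. Each defines an integrable structure $J'$ on $X_1$. By convexity we can choose $J'$ over the whole ball, equal to $J$ over the boundary.

The structures $J$ and $J'$ agree on the vertical tangent bundle and induce the same orientation on the quotient. So \eqref{e:cayley} joins them, keeping the fibres and $D$ holomorphic. Each $J_t$ is tamed by a closed form positive on the fibres plus a large multiple of an area form of $S$.
\end{proof}

\subsection{The stratification by \texorpdfstring{$(-2)$}{(-2)}-spheres}
Consider a family of pairs on $X_8$ over a manifold $\mB$. Let $C_1,\dots,C_r$ be the $(-2)$-spheres at $b\in\mB$, with classes $\alpha_1,\dots,\alpha_r$. We call $r$ the \emph{rank} of $b$. The $\alpha_j$ have positive area and pairwise non-negative products, so they are the simple roots of an ADE system $R_b$. Each connected component $Z$ of $\bigcup C_j$ is therefore a normal crossing tree. We stratify $\mB$ by the set $\{\alpha_j\}$, and write $\mB^\circ$ for the open stratum of rank $0$.

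In the integrable case the strata are cut out by periods of a holomorphic $2$-form. We need an infinitesimal substitute. On the canonical bundle $\Lambda^{2,0}$, the operator
\[
\eta\mapsto\big(d(\eta+\bar\eta)\big)^{2,1}
\]
is $\bar\partial$ plus an antilinear term of order zero. It pulls back to a real Cauchy--Riemann operator along any holomorphic map. Over a sphere on which $K$ has degree zero, its kernel has real dimension $2$, and nonzero solutions vanish nowhere. Write $V(C)$ for the kernel over a $(-2)$-sphere $C$, and $V(Z)$ for the continuous solutions over $Z$. Since $Z$ is a tree, $V(Z)\to V(C_j)$ is an isomorphism for each $C_j\subset Z$.

Trivialize the family near $b$, so that a tangent vector gives a variation $\dot J$. With $e$ a unit tangent vector of $C$ for a Hermitian metric, define
\[
\xi_C\colon T_b\mB\to V(C)^*,\qquad \xi_C(\dot J)(\eta)=\int_C \operatorname{Re}\eta(e,\dot Je)\,dA .
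\]
The integrand is the restriction to $C$ of a $2$-form which depends algebraically on $\eta$, $J$ and $\dot J$.

This map is the obstruction to deforming $C$ to first order. Indeed, $C$ deforms along a vector field $s$ if $(\dot J+\mathcal L_sJ)e\in TC$. Extend $\eta$ off $C$ and put $\theta=\operatorname{Re}\eta$. The equation for $\eta$ says that $\iota_sd\theta$ vanishes on $TC$. Differentiating the identity $\theta(e,Je)=0$ gives
\[
\theta(e,(\mathcal L_sJ)e)=-(\mathcal L_s\theta)(e,Je),
\]
which integrates to zero by Cartan's formula. So $V(C)$ annihilates the image of the normal operator, and by dimension it is dual to the cokernel.

A positive root $\gamma=\sum m_j\alpha_j\in R_b$ is supported in one component $Z$. Put $\xi_\gamma=\sum m_j\xi_{C_j}\colon T_b\mB\to V(Z)^*$.

\begin{lma}\label{l:limit}
Let $b_k\to b$, and let $C'_k$ be a $(-2)$-sphere of class $\gamma$ at $b_k$. Then $\gamma$ is a positive root of $R_b$, and $\xi_{C'_k}\to\xi_\gamma$ under suitable isomorphisms $V(C'_k)\cong V(Z)$.
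\end{lma}

\begin{proof}
All components of a Gromov limit have $K\cdot C=0$. So $C'_k$ converges to the connected divisor $\sum m_jC_j$.

Trivialize $\Lambda^{2,0}$ near $Z$, smoothly in the parameter. The operator defines an almost complex structure on its total space, whose holomorphic curves are the solutions over holomorphic curves in the base. On the disc bundle of radius $2$, this structure is tamed by the fibre area form plus a large multiple of a taming form of the base.

Let $\eta_k\in V(C'_k)$ have maximum norm $1$. The graphs have bounded area, so a subsequence converges to a stable map of genus zero. Each of its components is a solution over a constant map or a cover of some $C_j$. Such solutions form a $2$-dimensional space, so they are pulled back from $V(Z)$. By connectedness, all components come from one $\eta\in V(Z)$. It has maximum norm $1$, so it vanishes nowhere.

It follows that $\max|\eta_k|/\min|\eta_k|$ is bounded. Choose points $x_k\in C'_k$ converging to $x\in Z$, and identify $V(C'_k)$ with $V(Z)$ by evaluation at these points. Then the graph of the solution corresponding to $\eta$ converges as a current to the graph of $\eta$ over $\sum m_jC_j$. Since $\xi$ is the integral over the graph of a $2$-form on the total space, the lemma follows.
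\end{proof}

Call the family \emph{regular} at $b$ if $(\xi_{C_1},\dots,\xi_{C_r})$ is surjective. The classes of the $(-2)$-spheres at a nearby point are linearly independent in $R_b$. So by Lemma \ref{l:limit}, regularity is an open condition. Let $\mB_\gamma$ be the locus where $\gamma$ is the class of a $(-2)$-sphere. In a regular family the $\mB_\gamma$ are mutually transverse submanifolds of codimension $2$.

\begin{lma}\label{l:whitney}
The stratification of a regular family satisfies Whitney's conditions. At $b$, the tangent spaces of the stratum with spheres $\beta_1,\dots,\beta_s$ converge to $\bigcap_i\ker\xi_{\beta_i}$.
\end{lma}

\begin{proof}
The second claim follows from Lemma \ref{l:limit}. For the first, fix isomorphisms $V(Z)^*\cong\RR^2$. Choose coordinates $(x,z_1,\dots,z_r)$ centred at $b$, with $\mB_{\alpha_j}=\{z_j=0\}$ and $dz_j=\xi_{C_j}$ at $b$. Each non-simple positive root $\gamma$ has $\gamma\cdot\alpha_j<0$ for some $j$. For this $j$, positivity of intersections gives $z_j\ne0$ on $\mB_\gamma$. So the stratum of $b$ is $\{z=0\}$. Put $z(\gamma)=\sum m_jz_j$. We claim that
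\begin{equation}\label{e:secant}
z(\gamma)=o(|z|)\quad\text{on }\mB_\gamma,\text{ as the point tends to }b .
\end{equation}
This places every limit of secants in the limiting tangent space, which is condition (b).

We induct on the height of $\gamma$, the simple roots being clear. Choose $j$ as above. The map $\xi_{C_j}$ is surjective on $\ker\xi_\gamma$, and the tangent spaces of $\mB_\gamma$ converge to $\ker\xi_\gamma$. So near $b$ there is a bounded vector field on $\mB_\gamma$ along which $|z_j|$ decreases at unit speed. Along it, $z(\gamma)$ has derivative $o(1)$.

The flow line from $b'\in\mB_\gamma$ exists for time at most $|z_j(b')|$. So it converges to a point $b''\notin\mB_\gamma$ at distance $O(|z(b')|)$. At $b''$, Gromov compactness writes $\gamma$ as a sum of classes of $(-2)$-spheres of smaller height. By induction, $z(\gamma)(b'')=o(|z(b')|)$. The change in $z(\gamma)$ along the flow line is also $o(|z(b')|)$. This proves \eqref{e:secant}.
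\end{proof}

Call a covector conormal to the stratum at $b$ \emph{admissible} if it vanishes on none of the spaces $\bigcap\ker\xi_{\beta_i}$, $\beta_i\in R_b$, that are strictly larger than the tangent space of the stratum. The other conormal covectors form finitely many subbundles of corank at least $2$. So the admissible covectors over a connected stratum form a connected set. By Sard's theorem, a generic function is stratified Morse, with admissible differential at each critical point.

We use two facts from \cite[Part I, Chapters 7 and 10]{GM}. The Morse data of $\mB^\circ$ at a critical point is the product of the tangential and normal Morse data. The normal Morse data is constant on connected sets of nondegenerate conormal covectors.

\begin{lma}\label{l:morse}
In a regular family, the normal Morse data of $\mB^\circ$ for an admissible covector at a point of rank $r$ is an $(r-1)$-connected pair.
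\end{lma}

\begin{proof}
A regular subfamily of a regular family is transverse to the strata, so it has the same normal Morse data. By adding parameters, we can put a path of pairs and regular families through its endpoints into one regular family. So we may change the family, and we may deform $J$ as long as the set $\{\alpha_j\}$ is unchanged.

Straighten $J$ near $\bigcup C_j$. No new $(-2)$-sphere appears. Indeed its class $\gamma$ would be independent of the $\alpha_j$, so Theorem \ref{t:NM} gives a form taming $J$ which is negative on $\gamma$, and taming is $C^0$-open.

A neighbourhood of each $Z$ is now the minimal resolution of a Du Val singularity. Take the simultaneous resolutions of the versal deformations \cite{Bri}, and extend them over $X_8$ by a cut-off. The base is a neighbourhood of $0$ in the Cartan algebra $\CC^r$ of $R_b$, and the roots are the periods of the holomorphic $2$-form. So this family is regular, and its open stratum is the complement $Q$ of the root hyperplanes.

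An admissible covector is $\operatorname{Re}\lambda$, where $\lambda$ is a complex linear form vanishing on no nonzero flat. The normal Morse data has the homotopy type of $(Q,Q\cap\{\lambda=-1\})$. This pair is $(r-1)$-connected by the Zariski--Lefschetz theorem for a generic hyperplane section \cite{HL}.
\end{proof}

\subsection{Moving the points along the cubic}
Consider a family $(J_s,D_s)$ of pairs on $\CP^2$ over a manifold $S$, integrable near $D_s$. Let $\mB\to S$ be the bundle with fibre $D_s^8$. At $(s,q_1,\dots,q_8)$, blow up $q_1,\dots,q_8$ in turn on the proper transform of $D_s$. This gives a family of pairs on $X_8$ over $\mB$.

A $(-2)$-sphere in this family is of one of two kinds. It may have class $E_a-E_b$, and then $q_a=q_b$; we call this a \emph{collision}. Otherwise it has degree $1$, $2$ or $3$, with nonzero multiplicities $(1^3)$, $(1^6)$ or $(2,1^7)$. If $q_i$ coincides with another point, then $i$ occurs in a collision.

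We will use the following observation twice.
\begin{itemize}
\item[$(*)$] Suppose $C$ is created at the $i$-th blow-up from an exceptional sphere through $q_i$. Then $\xi_C$ is an isomorphism on $T_{q_i}D$, and vanishes on the directions of the later points.
\end{itemize}
Indeed, the exceptional sphere is rigid and transverse to $D$, and the cokernel for $C$ is its normal line at $q_i$. The later blow-ups take place away from $C$.

\begin{lma}\label{l:rank2}
Every limit of tangent spaces to a stratum of rank at most $2$ surjects onto $TS$.
\end{lma}

\begin{proof}
Let $b_k\to b$ be a sequence in such a stratum. For a sphere of class $\alpha$ on it, let $P_\alpha=\lim T_{b_k}\mB_\alpha$. For a collision, $P_\alpha$ is tangent to the diagonal $\{q_a=q_b\}$. So the lemma is clear if all the spheres are collisions.

Suppose $\alpha$ has positive degree, $\alpha\cdot E_i=1$, and $i$ occurs in no collision at $b_k$. We claim that $P_\alpha$ is complementary to $T_{q_i}D$. Reorder the blow-ups so that $q_i$ comes last, which does not change the family near $b_k$. In the reordered family, $E_i$ is an embedded sphere at $b$ as well. Write $\alpha=\sum m_j\alpha_j$ there. Exactly one component meets $E_i$; it meets it once and has multiplicity one. The other components are unaffected by moving $q_i$. So $\xi_\alpha$ is an isomorphism on $T_{q_i}D$ by $(*)$, and the claim follows from Lemma \ref{l:limit}. This settles rank $1$.

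In rank $2$, we can name the classes $\alpha,\beta$ so that such an $i$ exists with $\beta\cdot E_i=0$. If $\beta$ is a collision, this holds because $\alpha$ has at least three multiplicities equal to $1$. Otherwise it follows from the list of multiplicities, as two distinct classes of degree $3$ have product $-1$ and cannot occur together. Then $P_\beta$ contains $T_{q_i}D$, and it surjects onto $TS$ by the preceding paragraphs. Lift a vector of $TS$ to $P_\beta$, and correct it by an element of $T_{q_i}D$ so that it lies in $P_\alpha$.
\end{proof}

\begin{prp}\label{p:pairs}
The map $\pi_1(\mP^{\inte})\to\pi_1(\mP)$ is an isomorphism.
\end{prp}

\begin{proof}
Straighten near $D\cup E_1\cup\dots\cup E_8$ and blow down. This gives a map $\mP\to\mC$ whose pull-back to a family over $S$ is $\mB^\circ\to S$. The map $\mP^{\inte}\to\mC^{\inte}$ is a fibre bundle. Its fibre $\Phi$ is the set of $q\in D^8$ for which no root restricts trivially to $D$. With a flex as origin, this is the complement of a fixed arrangement of subtori. By Proposition \ref{p:cubic} and the five lemma, it suffices to show that the map from $\Phi$ to the homotopy fibre of $\mP\to\mC$ is $2$-connected.

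A relative homotopy class of dimension $d\le2$ is given by a family over a Euclidean space $S$, integrable at $0$, and a map $(B^d,\partial B^d)\to(\mB^\circ,\Phi)$. We must deform this map into $\Phi$, and we are free to enlarge the family.

First we make the family regular over a closed ball whose interior contains the image of $B^d$. By $(*)$, the maps $\xi_C$ of the collisions are independent on $TD^8$. Each other $\xi_C$ can be prescribed by a variation of $J_s$ supported near a point of $C$ which lies on no other $(-2)$-sphere and not on $D_s$. By openness and compactness, finitely many such variations suffice. Add them as new coordinates of $S$, suitably rescaled.

The fibre $D^8$ over $0$ is itself a regular family. Indeed, if $C$ deforms to first order, then $\mathcal O(C)|_D$ stays trivial to first order. So on this fibre $\xi_C$ has the same kernel as $\sum_i(C\cdot E_i)\,dq_i$. These forms are independent for independent classes in $K^\perp$. Hence $\mB\to S$ is a proper stratified submersion near $0$. Put $\tau=|s|^2$. By Thom's isotopy lemma, $\Phi\simeq\mB^\circ\cap\{\tau\le\eps\}$ for small $\eps$.

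On $\{\tau\ge\eps\}$, Lemma \ref{l:rank2} shows that $d\tau$ is nonzero on the compact set of limits of tangent spaces to strata of rank at most $2$. This persists when we perturb $\tau$ there to a stratified Morse function with admissible critical covectors. So all its critical points have rank at least $3$. By Lemma \ref{l:morse}, each attaches a $2$-connected pair. Therefore $(\mB^\circ\cap\{\tau\le R\},\Phi)$ is $2$-connected for each regular value $R$ in our range, as required.
\end{proof}

\subsection{Forgetting the cubic, and Main Theorem 1}

\begin{proof}[Proof of Theorem \ref{t:E} for $k=8$]
On a surface in $\mM^8$, the class $-K$ has least positive area. So every divisor in it is a single curve. By adjunction this curve is a smooth torus, a sphere with one node, or a sphere with one non-immersed point. We call the last kind cuspidal. The first two kinds are automatically regular \cite{HLS}. In particular, $\mP\to\mM^8$ has local sections through every point.

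Let $\mM'\subset\mM^8$ be the open set with no cuspidal curve. The space of curves of class $-K$ is proper over $\mM'$. A sequence of embedded tori converging to a nodal curve must smooth the node, because a transverse double point persists. By Sikorav \cite[Corollary 1]{Sik}, near a nodal curve this space is the product of $\CC$ with the parameter space, the nodal curves corresponding to $0\in\CC$. So over any family in $\mM'$ it is a bundle of closed surfaces, in which the nodal curves form a finite covering. Hence $\mP\to\mM^8$ is a fibration over $\mM'$.

A non-immersed point imposes two real conditions \cite{Wen}. So a generic path lies in $\mM'$, and a generic disc contains finitely many cuspidal curves. In particular $\mM'$ is connected. We may therefore take the fibre to be the space $L$ of smooth anticanonical curves on a general del Pezzo surface, which is connected. Each member of a generic disc has only countably many singular curves of class $-K$. It has a curve of this class through every point, as the Gromov invariant is $1$. So it has a smooth one.

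It follows that $\pi_1(\mP)\to\pi_1(\mM^8)$ is surjective. A loop in its kernel projects to the boundary of a generic disc. Choose local sections near the cuspidal members, and use the fibration over the rest of the disc. This shows that the kernel is the normal closure of $\pi_1(L)$.

The space $\mP^{\inte}$ is equivalent to a Zariski open subset of a $\CP^1$-bundle over $M_8$. So $\pi_1(\mP^{\inte})\to\pi_1(M_8)$ is surjective and kills $\pi_1(L)$. Together with Proposition \ref{p:pairs}, this shows that $\pi_1(M_8)\to\pi_1(\mM^8)$ is bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:E} for $k=7,6,5$]
Assume the result for $k+1$. On $X_{k+1}$ take $v=(1|\frac13,\dots,\frac13,c)$ with $c<\frac13$. Then $G(v)=\pi_1(\mM^k)$ by Proposition \ref{p:AD}. By Proposition \ref{p:stab}, the map $\pi_1(\mM^{k+1})\to\pi_1(\mM^k)$ is surjective, and its kernel is normally generated by one meridian for each root $\alpha$ with $\alpha\cdot E_{k+1}>0$.

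Choose this meridian to bound a holomorphic disc centred at a weak del Pezzo surface whose only $(-2)$-curve has class $\alpha$. Contracting $E_{k+1}$ gives a disc in $M_k$. So the meridian dies under the surjection $\pi_1(M_{k+1})\to\pi_1(M_k)$, and the result for $k$ follows.
\end{proof}

Five points in general position lie on a unique smooth conic, so $\pi_1(M_5)=\pi_0\Diff^+(S^2,5)$. Thus Theorem \ref{t:main1} follows from Proposition \ref{p:AD} and Theorem \ref{t:E}. Corollary \ref{c:dP} follows from \eqref{e:smc}, since the fundamental group of a quasi-projective variety is finitely presented.

\section{On \texorpdfstring{$(-1)$}{(-1)}-tori and infinite generation}

In this section we prove Main Theorem 2, and show that Main Theorem 1 is sharp. Fix a class $u=(1|u_1,\dots,u_n)$ with $u_1>\dots>u_n>0$ and $\sum u_i<1$. Then $\mS(u)$ consists of negative roots. So $\mS(u)\subset\mS(w)$ for every reduced $w$, and $G(u)=1$ by Theorem \ref{t:main1}.

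A plane curve of degree $d$ has multiplicities at most $d$. By Theorem \ref{t:NM}, every blow-up of a tamed $\CP^2$ at distinct points therefore lies in $\mM_u$. The same holds for any reduced class with $\sum c_i<1$.

\subsection{Walls with finitely many components}

\begin{proof}[Proof of Theorem \ref{t:main2}(1)]
Apply Proposition \ref{p:stab} with $v=u$. The walls of spheres are connected. By Lemma \ref{l:tori} and the action of $W$, it suffices to show that $\mW_{T_1}$ and $\mW_{T_2}$ have finitely many components.

On a generic member of $\mW_{T_m}$, the spheres $E_i$ are embedded and transverse to the torus. Straighten and blow them down. We obtain an irreducible plane curve of genus one and degree $3m$, with marked points $p_1,\dots,p_n$. For $m=1$ the curve is smooth and contains $p_1,\dots,p_{10}$. For $m=2$ its singularities are nodes at $p_1,\dots,p_9$, and it contains $p_{10}$. The other points lie off the curve.

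Shevchishin \cite{She} proved that irreducible symplectic curves in $\CP^2$ with positive nodes, of the same degree and the same genus $g\le4$, are isotopic through such curves. For smooth cubics this is due to Sikorav \cite{Sik}. Along an isotopy, choose tamed structures which make the curve holomorphic and are integrable near the marked points, and blow up. The marked points other than nodes vary in connected spaces. So $\mW_{T_1}$ is connected, and $\mW_{T_2}$ has at most $9!$ components.
\end{proof}

\subsection{A wall with infinitely many components}
For a torus $T\subset X_9$, let $o(T)$ be the order of the quotient of $\pi_1(X_9\setminus T)$ by the normal closure of the cube of a normal circle.

\begin{lma}\label{l:braid}
The invariant $o$ takes infinitely many values on embedded symplectic tori of class $3F$ in a rational elliptic surface $X_9$.
\end{lma}

\begin{proof}
Let $S^1\times S^1\times D^2$ be a neighbourhood of a smooth fibre. Its complement is simply connected. For a $3$-strand braid $\beta$ with connected closure $\hat\beta\subset S^1\times D^2$, put $T=S^1\times\hat\beta$. This torus has class $3F$, and it is symplectic once the braid is shrunk towards the core. By van Kampen's theorem,
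\[
\pi_1(X_9\setminus T)=\Pi/\langle\!\langle\beta(x_i)x_i^{-1}\rangle\!\rangle,\qquad
\Pi=\langle x_1,x_2,x_3\mid x_1x_2x_3\rangle ,
\]
where the $x_i$ are normal circles.

The squares of the two Artin generators act on $\Pi$ as conjugation by $x_3^{-1}$ and $x_1^{-1}$. The braid automorphism
\[
(x_1,x_2,x_3)\mapsto(x_2,\ x_3,\ (x_2x_3)^{-1}x_1x_2x_3)
\]
acts on $\Pi$ as the cyclic permutation. So for every $g\in\Pi$, some $\beta$ with connected closure acts as the cyclic permutation followed by conjugation by $g$.

The group $\Gamma=\Pi/\langle\!\langle x_i^3\rangle\!\rangle$ acts faithfully on $\CC$, with the $x_i$ rotating by $\zeta=e^{2\pi i/3}$ about the vertices of an equilateral triangle. Its translations form a lattice $\Lambda\cong\ZZ[\zeta]$ of index $3$. The cyclic permutation is conjugation by a rotation $\rho$ of order $3$ about the centre of the triangle.

Choose $g$ so that $g\rho$ is a translation, by $t\ne0$ say. The possible $t$ fill a coset of $\Lambda$. Each $\beta(x_i)x_i^{-1}$ is then the translation by $(1-\zeta)t$. Hence
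\[
o(T)=3\,[\Lambda:\ZZ[\zeta](1-\zeta)t],
\]
which is a fixed positive multiple of $|t|^2$.
\end{proof}

Let $n=10$, so that $T_1=-K$. On $\mM_u\cap\mW_{T_3}$, the sphere $E_{10}$ is embedded and meets the wall torus once, transversally. So the invariant $o$ of the blown-down torus is a locally constant function on this wall.

We wish to count the crossings of $\mW_{T_3}$ with a given value of $o$. Tori of class $T_3$ may degenerate to covers of a torus of class $T_1$. We therefore work in the open set $\mV\subset\mM_u$ where $T_1$ is not effective.

\begin{lma}\label{l:count}
In a generic family in $\mV$ of dimension at most $3$, the locus $\mW_{T_3}$ is closed. Counting its points with signs, separately for each value of $o$, defines a homomorphism $\nu\colon H_2(\mV)\to\bigoplus_o\ZZ$.
\end{lma}

\begin{proof}
A limit of wall tori is a connected divisor of class $T_3$. Since $T_3^2<0$, it has a component of negative square whose class $A$ satisfies $A\cdot T_3<0$. This class is not exceptional, by Lemma \ref{l:tori}. It is not a positive root, since $T_3$ is dominant. So the component is a wall torus and $A=\sigma T_m$. By \eqref{e:dom}, $A\cdot T_3=-1$.

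Suppose its multiplicity is at least $2$. Then $u(T_3)\ge2u(T_m)$, which forces $m=1$ because $u(F)>u_{10}$. So $A=\sigma(-K)=T_1$, which is excluded on $\mV$. Hence the multiplicity is $1$. Since $(T_3-A)\cdot A=0$, the rest of the divisor is disjoint from this torus, and so it is empty.

Thus a generic family over a closed oriented surface meets the wall in a finite set. A generic bordism meets it in a compact oriented $1$-manifold, along which $o$ is locally constant.
\end{proof}

\begin{lma}\label{l:fg}
The group $H_2(\mV)$ is finitely generated.
\end{lma}

\begin{proof}
Put $\mW=\mM_u\cap\mW_{T_1}$. On a plain or simple surface in $\mM_u$, a divisor of class $T_1$ has a component with $K\cdot C>0$, which must be a wall torus. Its $u$-area is at least $u(T_1)$ by \eqref{e:dom}, so it is the whole divisor. Hence the open set $\mV\cup\mW$ contains all generic families in $\mM_u$ of dimension at most $3$. The Gysin sequence of the closed submanifold $\mW\subset\mV\cup\mW$ gives an exact sequence
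\[
H_1(\mW)\to H_2(\mV)\to H_2(\mM_u).
\]

The group $H_2(\mM_u)=\pi_2(\mM_u)$ is finitely generated. This follows by applying Proposition \ref{p:tower}(2) repeatedly with $\mE$ empty, since $\pi_1\Symp(X_4)$ is finitely generated \cite{LL20}.

Generic paths in $\mW$ lie in the open subset where all $E_i$ are embedded. Blowing down identifies this subset with the bundle over $\mC$ whose fibre is the space of ten distinct ordered points on $D$. By Proposition \ref{p:cubic}, it is connected and has finitely generated fundamental group. So $H_1(\mW)$ is finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main2}(2)]
By Proposition \ref{p:tower}(1), we may assume $n=10$. Since $h(w)\ge3$, neither $T_1$ nor $T_3$ is effective on $\mM_w$. So $\mM_w\cap\mM_u$ lies in $\mV$ and misses $\mW_{T_3}$. Its fundamental group is $G(w)$, by Proposition \ref{p:stab}.

Take tori as in Lemma \ref{l:braid} with distinct invariants $o_1,o_2,\dots$. Make the $j$-th one holomorphic, blow up a point on it, and perturb within the wall. This gives a simple surface in $\mW_{T_3}$ with invariant $o_j$. It lies in $\mM_u$, and in $\mV$ by the first paragraph of the proof of Lemma \ref{l:fg}. Let $\Delta_j\subset\mV$ be a small generic transverse disc, meeting $\mW_{T_3}$ only at this surface, positively. Its boundary $\mu_j$ is plain, so it lies in $\mM_w\cap\mM_u$.

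Suppose $\sum a_j\mu_j$ bounds a chain in $\mM_w\cap\mM_u$. Subtracting this chain from $\sum a_j\Delta_j$ gives a class in $H_2(\mV)$ on which $\nu$ takes the value $(a_j)$. By Lemma \ref{l:fg}, the image of $\nu$ involves only finitely many coordinates. So all but finitely many of the $\mu_j$ are linearly independent in $H_1(G(w))$.
\end{proof}

\subsection{Sharpness of Main Theorem 1}

\begin{prp}\label{p:sharp}
The class $w=(1|\frac3{10},\dots,\frac3{10})$ on $X_{11}$ has type $\aA$ and $c_1+\dots+c_{10}=3$, and $G(w)\ne1$.
\end{prp}

\begin{proof}
The class is reduced of positive square, and $\Gamma_L(w)=\aA_{10}$. Let $v=(1|c,\dots,c)$ with $c<\frac1{11}$. It has the same sign as $w$ on every root, so $\mS(v)\subset\mS(w)$.

Put $A_k=-K+E_k$, so that $w(A_k)=0$. On a plain or simple surface in $\mM_v$, a divisor of class $A_k$ has a component of non-positive $w$-area, which must be a wall torus. Its $v$-area is at least $v(T_1)=v(A_k)$, so it is the whole divisor. Counting crossings of $\mW_{A_k}$ therefore defines $\nu_k\colon H_2(\mM_v)\to\ZZ$.

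We claim that $\nu_1\equiv\nu_2\pmod3$. All $E_i$ have least $v$-area, so they can be blown down together. By Gromov's theorem $\Symp(\CP^2)\simeq PU(3)$ \cite{Gr}, a family in $\mM_v$ over a closed surface deforms to the blow-up of a projective bundle $\mathbb P(V)$ along disjoint sections $p_1,\dots,p_{11}$. There $A_k$ is effective exactly where the determinant of
\[
\operatorname{Sym}^3V^*\to\bigoplus_{i\ne k}p_i^*\mathcal O(3)
\]
vanishes. For generic sections, its zeros are the transverse crossings of $\mW_{A_k}$, with the same signs. So $\nu_1-\nu_2=3\deg p_2^*\mathcal O(1)-3\deg p_1^*\mathcal O(1)$, which proves the claim.

If a meridian of $\mW_{A_1}$ were trivial in $G(w)=\pi_1(\mM_w\cap\mM_v)$, we would obtain a sphere in $\mM_v$ with $\nu_1=\pm1$ and $\nu_2=0$. This contradicts the claim.
\end{proof}

\appendix
\section{A Nakai--Moishezon criterion for tamed structures}\label{a:NM}

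We prove Theorem \ref{t:NM}. Fix a Hermitian metric. A \emph{positive current} $T$ is given by a finite positive measure on the bundle of complex tangent lines $\ell$, which we regard as unit bivectors. Sullivan's criterion \cite{Sul} says that a class $x$ contains a form taming $J$ if and only if $x\cdot T>0$ for every nonzero closed positive current $T$.

The next lemma is modelled on Siu's decomposition and Demailly's regularization in complex geometry. For the decomposition in the almost complex case, see also \cite{Elk}.

\begin{lma}\label{l:siu}
Let $C$ be a curve and $T$ a closed positive current. Then $T=\lambda[C]+T'$, where $\lambda\ge0$ and $T'$ is a closed positive current with $T'\cdot C\ge0$.
\end{lma}

\begin{proof}
Choose vector fields $V_1,\dots,V_N$ spanning $TX$, and let $\phi_y$ be the time one flow of $\sum y_iV_i$. Let $\rho\ge0$ be a bump function on $\RR^N$ of integral $1$, positive near $0$. The average
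\[
\Theta_\eps=\int(\phi_{\eps y})_*[C]\,\rho(y)\,dy
\]
is a smooth closed $2$-form dual to $C$, supported within distance $O(\eps)$ of $C$. Below, $a$ and $M$ denote positive constants independent of $\eps$.

For a complex line $\ell$ at $x$, we have $\Theta_\eps(\ell)=\int P\wedge\ell\;dm_x(P)$. Here $P$ runs over the unit tangent bivectors at $x$ of the translates of $C$. The positive measure $m_x$ has mass at most $M\eps^{-2}$, since $C$ has area $O(\eps^2)$ in balls of radius $\eps$. Its mass is at least $a\eps^{-2}$ if $\operatorname{dist}(x,C)\le a\eps$.

Both bivectors are decomposable, so
\[
2P\wedge\ell=|(P-\ell)^-|^2-|(P-\ell)^+|^2 .
\]
All complex lines at $x$ have the same self-dual part, and $P$ is within $O(\eps)$ of a complex line. Hence $P\wedge\ell\ge\frac12|P-\ell|^2-M\eps^2$. In particular,
\begin{equation}\label{e:lower}
\Theta_\eps(\ell)\ge-M\quad\text{everywhere}.
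\end{equation}

Near a smooth point of $C$, let $f$ be an $\RR^2$-valued defining function. There the norm of $df$ on $\ell$ is at most $M(|P-\ell|+\eps)$. The number $T(\Theta_\eps)=T\cdot C$ does not depend on $\eps$, so in this chart
\begin{equation}\label{e:energy}
\int_{|f|<a\eps}\big|df|_\ell\big|^2\,dT\le M\eps^2 .
\end{equation}

Let $T_C$ be the part of $T$ lying over $C$. By \eqref{e:energy}, it is tangent to $C$ along the smooth locus. Let $\beta$ be a $1$-form supported in the chart. Let $\chi_\eps=\chi(f/\eps)$ be a cut-off equal to $1$ near $C$ and supported in $\{|f|<a\eps\}$. Then
\[
T_C(d\beta)=\lim_{\eps\to0} T(\chi_\eps\, d\beta)=-\lim_{\eps\to0} T(d\chi_\eps\wedge\beta).
\]
By Cauchy--Schwarz and \eqref{e:energy}, the square of the last term is at most a constant times the mass of $T$ over $\{0<|f|<a\eps\}$, which tends to zero. So $T_C$ is closed along the connected smooth locus, and equals $\lambda[C]$ there.

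The current $T$ has no mass over a point, as one sees by testing it on the forms $d(\chi(x/\eps)\,x_i\,dx_j)$. Therefore $T_C=\lambda[C]$, and $T'=T-T_C$ is closed and positive with no mass over $C$. By \eqref{e:lower}, $T'\cdot C=\lim T'(\Theta_\eps)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:NM}]
Necessity is clear. Suppose $w$ is positive on all curves but lies outside the open convex cone $\mathcal K$ of classes of forms taming $J$. Choose $w_0\in\mathcal K$, and let $v$ be the point of the segment from $w_0$ to $w$ which lies on $\partial\mathcal K$. Then $v$ is a symplectic class, positive on all curves and non-negative on all closed positive currents. By Sullivan's criterion, $v\cdot T=0$ for some nonzero closed positive $T$. This forces $\lambda=0$ in Lemma \ref{l:siu}. So $T\cdot C\ge0$ for every curve $C$.

For small $\eps>0$, choose a rational symplectic class $x$ so close to $v-\eps w_0$ that $v-x\in\mathcal K$. By Taubes' theorem and the wall-crossing formula, a large multiple of $x$ has nonzero Gromov invariant \cite{Tau,McD98,LLiu}. So this multiple is effective for $J$, and $x\cdot T\ge0$. But then $v\cdot T=x\cdot T+(v-x)\cdot T>0$, a contradiction.
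\end{proof}

\end{document}
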